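\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bA}{{\mathfrak A}}
\newcommand{\bB}{{\mathfrak B}}
\newcommand{\bC}{{\mathfrak C}}
\newcommand{\bD}{{\mathfrak D}}
\newcommand{\bE}{{\mathfrak E}}
\newcommand{\bN}{{\mathfrak N}}
\newcommand{\bP}{{\mathfrak P}}
\newcommand{\bU}{{\mathfrak U}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Homomorphism preservation and a dichotomy for Monadic NP]{A homomorphism preservation theorem and a complexity dichotomy for Monadic NP}
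\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monadic NP is the fragment of existential second-order logic in which only sets are guessed, while the first-order part is unrestricted. We prove that every class of finite structures that is definable in monadic NP and closed under inverse homomorphisms is definable in the logic MMSNP of Feder and Vardi. This was known for first-order sentences (Rossman) and for sentences with a universal first-order part (Feder and Vardi). It follows that every constraint satisfaction problem in monadic NP is in P or NP-complete and satisfies the Bodirsky-Pinsker conjecture, and that an algorithm can tell the two cases apart. The preservation theorem remains true if, in place of sets, one guesses relations of degree $N^{o(1)}$ on an input with $N$ elements, and this bound is optimal. The proof combines Rossman's finite saturation theorem with a random construction in which a large substructure can be exchanged without affecting the first-order part.
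\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Monadic NP is the existential fragment of monadic second-order logic. A problem in this logic asks ``can the elements of the input be coloured so that a fixed first-order sentence becomes true?'' Graph $3$-colourability is such a problem. So are the questions whether a graph is disconnected, and whether it has a set of vertices that meets every closed neighbourhood exactly once. The logic is a classical object of finite model theory, where much work has gone into showing that particular problems cannot be expressed in it~\cite{AF90,FSV95,Sch96}.

In their search for a large fragment of NP without problems of intermediate complexity, Feder and Vardi~\cite{FV98} isolated a much smaller logic, Monotone Monadic SNP (MMSNP). Its first-order part must be universal, may not use equality, and may use the input relations only negatively. They showed that lifting either of the last two restrictions yields all of NP up to polynomial-time equivalence. Monadic NP as a whole therefore has no complexity dichotomy, unless P equals NP. By contrast, every problem in MMSNP is in P or NP-complete. This follows from their work together with the results of Kun~\cite{Kun13}, Bulatov~\cite{Bul17}, and Zhuk~\cite{Zhu20}.

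The problems in MMSNP share a semantic property with all constraint satisfaction problems (CSPs): they are \emph{closed under inverse homomorphisms}, that is, a structure that maps homomorphically to a yes-instance is a yes-instance. Do the syntactic restrictions of MMSNP achieve anything beyond this closure property? Two cases of the question have been settled. Feder and Vardi~\cite{FV03} proved that if the first-order part is universal and the problem has the closure property, then it is in MMSNP. Rossman's homomorphism preservation theorem~\cite{Ros08} gives the same conclusion when the first-order part is arbitrary but no sets are guessed. Neither argument covers the interaction of guessed sets with alternating quantifiers. In that case the sets can, for example, single out a unique neighbour of each vertex, and such a choice does not survive taking homomorphic preimages.

\subsection*{Infinite-Domain Constraint Satisfaction and Monadic NP}
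Bodirsky and Pinsker have conjectured an algebraic criterion for the tractability of CSPs of first-order reducts of finitely bounded homogeneous structures (see~\cite{BPP21}). Bodirsky, Madelaine, and Mottet~\cite{BMM21} verified the conjecture for the CSPs in MMSNP, and showed that the border between the tractable and the hard cases is decidable. Their work is the starting point of this article.

For larger logics the picture is less complete. Bodirsky, Kn\"auer, and Rudolph~\cite{BKR21} proved that every CSP in monadic second-order logic has an $\omega$-categorical template. This does not give a dichotomy, since such templates have CSPs that are complete for arbitrary levels of the polynomial hierarchy~\cite{GR26}. In another direction, Barsukov, Feller, Hadek, and Perinti~\cite{BFHP26} obtained a dichotomy for colouring \emph{edges} so as to avoid a finite set of coloured cliques. We know of no earlier classification of the CSPs in monadic NP.

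\subsection*{Results}
Our main result is a semantic characterisation of MMSNP.

\begin{theorem}\label{thm:main}
A class of finite structures is definable in MMSNP if and only if it is definable in monadic NP and closed under inverse homomorphisms.
\end{theorem}

The classification of~\cite{BMM21} thus covers all CSPs in monadic NP.

\begin{theorem}\label{thm:dichotomy}
Every problem in monadic NP that is closed under inverse homomorphisms is in P or NP-complete. If $\bB$ is an $\omega$-categorical structure such that $\Csp(\bB)$ is in monadic NP, then either
\begin{itemize}
\item $\Pol(\bB)$ has a uniformly continuous minor-preserving map to the clone of projections, and $\Csp(\bB)$ is NP-complete, or
\item it has no such map, and $\Csp(\bB)$ is in P.
\end{itemize}
\end{theorem}

The proof uses very little about the guessed relations. They may have any arity, and they may be subject to an arbitrary side condition, as long as each element is related to few others. The precise definition is given in Section~\ref{sect:witnesses}.

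\begin{theorem}\label{thm:small}
Let $\cK$ be a class of finite structures that is defined by a first-order sentence with witnesses of degree $N^{o(1)}$, where $N$ is the number of elements. If $\cK$ is closed under inverse homomorphisms, then it is definable in MMSNP. The statement fails for witnesses of degree $O(N^\varepsilon)$, for every $\varepsilon>0$.
\end{theorem}

This covers monadic NP with a built-in successor relation, as well as sentences that guess permutations or matchings. The translation into MMSNP is effective.

\begin{theorem}\label{thm:effective}
There is an algorithm which, given a monadic NP sentence whose class of finite models is promised to be closed under inverse homomorphisms, computes an equivalent MMSNP sentence.
\end{theorem}

The theorems also give lower bounds. As an example, we show that monadic NP cannot express that the edges of a graph have a $2$-colouring without monochromatic triangles (Proposition~\ref{prop:triangle}). We do not settle the Bodirsky-Pinsker conjecture in general.

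\subsection*{Overview}
Sections~\ref{sect:csps} and~\ref{sect:logics} introduce the logics and state the results that we quote. Section~\ref{sect:local} develops the tools, Section~\ref{sect:preservation} proves the preservation theorem, and Section~\ref{sect:consequences} derives its consequences.

Let $\bA$ be a yes-instance. The task is to colour $\bA$, with a bounded number of colours, so that every coloured structure whose small substructures map to the coloured $\bA$ is a yes-instance, too. We argue as follows.
\begin{enumerate}
\item Suppose that each colouring $\chi$ of $\bA$ has a counterexample $\bB_\chi$. Rossman's theorem provides a preimage of the coloured $\bA$ that first-order logic cannot distinguish from a structure to which $\bB_\chi$ maps. We collect these preimages, for all $\chi$, in a single structure $\bD$.
\item We scatter many copies of $\bD$ at random over a blow-up of $\bA$. The result maps to $\bA$, so it is a yes-instance and has a witness.
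\item The witness gives each vertex a local type. Taking the most frequent type over each element of $\bA$ yields a colouring $\chi$, and some copy of $\bD$ is coloured according to $\chi$.
\item In this copy we exchange the part that belongs to $\chi$ for its indistinguishable partner. The old witness still works, although $\bB_\chi$ maps to the new structure.
\end{enumerate}

Several ingredients have well-known ancestors. The random construction descends from those of Erd\H{o}s and Hajnal~\cite{EH66} and of Feder and Vardi~\cite{FV98}. Fixing a random structure before the witness is chosen, and modifying it afterwards, is the method of Ajtai and Fagin~\cite{AF90}. The game strategy in Lemma~\ref{lem:substitution} follows an idea of Schwentick~\cite{Sch96}. What is new is their combination with Rossman's theorem, which turns a method for proving lower bounds into one that produces an MMSNP sentence.

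\section{Constraint Satisfaction Problems}\label{sect:csps}
Signatures are finite and relational, and all arities are positive. Structures are non-empty, and they are finite unless they serve as templates. We write $[n]$ for $\{1,\dots,n\}$ and $A$ for the domain of $\bA$.

We write $\bA\to\bB$ if there is a homomorphism from $\bA$ to $\bB$, and then say that $\bA$ \emph{maps to} $\bB$. Two structures are \emph{homomorphically equivalent} if each maps to the other. For a template $\bB$, the class of finite structures that map to $\bB$ is denoted by $\Csp(\bB)$. A class $\cK$ is \emph{closed under inverse homomorphisms} if $\bA\to\bB$ and $\bB\in\cK$ imply $\bA\in\cK$.

The union $\bA\cup\bB$ is formed by taking the union of the domains, which may overlap, and of each relation. A relation missing from one of the signatures counts as empty. The disjoint union is written $\bA\sqcup\bB$. In the \emph{Gaifman graph} of a structure, two distinct elements are adjacent if they occur in a common tuple. The \emph{degree} of a structure is the maximum degree of this graph.

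\subsection{Logic perspective}
We write $\bA\equiv_q\bB$ if $\bA$ and $\bB$ satisfy the same first-order sentences of quantifier rank at most $q$. Equivalently, Duplicator wins the $q$-round Ehrenfeucht-Fra\"iss\'e game on $\bA$ and $\bB$. For a given signature and a given $q$, one can compute an upper bound on the number of classes of $\equiv_q$. Disjoint unions respect $\equiv_q$. See~\cite{Lib04} for these facts. We need the following variant for structures that are glued at one point.

\begin{lemma}\label{lem:gluing}
Let $q\geq1$, and let $\bC_0,\dots,\bC_p$ be structures of the same signature, any two of which have exactly the element $v$ in common. Suppose that some unary symbol denotes $\{v\}$ in each of them. If $\bC_p\equiv_q\bC_i$ for at least $q$ indices $i<p$, then
\[\bC_0\cup\dots\cup\bC_p\;\equiv_q\;\bC_0\cup\dots\cup\bC_{p-1}.\]
\end{lemma}
\begin{proof}
Duplicator answers $v$ by $v$. When Spoiler chooses another element from a summand that has not been visited, she pairs this summand with an unvisited equivalent summand on the other side. One exists, because each class of $\equiv_q$ has equally many summands on the two sides or at least $q$ on both. Within each pair she follows a winning strategy for the $q$-round game. A move on $v$ is counted as a move in all of these games, including those that start later.

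A tuple with an entry other than $v$ can belong to a relation only inside one summand, and is taken care of by the game for that summand. The tuples $(v,\dots,v)$ belong to the same relations on both sides, because $\bC_p$ is equivalent to another summand.
\end{proof}

The next statement is the saturation result from which Rossman deduces the homomorphism preservation theorem for finite structures.

\begin{theorem}[{Rossman~\cite[Section 5]{Ros08}}]\label{thm:rossman}
From a signature and a number $q$ one can compute a number $\rho$ with the following property. If two finite structures $\bA$ and $\bB$ of this signature satisfy the same existential positive sentences of quantifier rank at most $\rho$, then there are finite structures $\widetilde\bA$ and $\widetilde\bB$, homomorphically equivalent to $\bA$ and to $\bB$ respectively, such that $\widetilde\bA\equiv_q\widetilde\bB$.
\end{theorem}

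\subsection{The infinite-domain dichotomy conjecture}
The notions in this subsection are needed only to state the algebraic consequences; we refer to~\cite{BMM21} for their definitions. The clone of polymorphisms of a template $\bB$ is denoted by $\Pol(\bB)$. The clone of projections is always taken on a two-element set.

\begin{conjecture}[Bodirsky and Pinsker, in the form used in~\cite{BMM21}]
Let $\bB$ be a first-order reduct of a finitely bounded homogeneous structure. Then $\Csp(\bB)$ is in P unless $\Pol(\bB)$ has a uniformly continuous minor-preserving map to the clone of projections.
\end{conjecture}

\section{MMSNP and Monadic NP}\label{sect:logics}
Fix an input signature $\tau$. A \emph{monadic NP sentence} has the form $\exists X_1,\dots,X_c\,\theta$, where the $X_i$ are new unary symbols and $\theta$ is any first-order sentence, possibly with equality. It is an \emph{MMSNP sentence} if $\theta$ has the form
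\[\forall\bar x\,\bigwedge_j\neg(\alpha_j\wedge\beta_j),\]
where each $\alpha_j$ is a conjunction of atoms with symbols from $\tau$, and each $\beta_j$ is a conjunction of atoms and negated atoms with symbols among the $X_i$. Pulling back the sets $X_i$ along a homomorphism shows that the models of an MMSNP sentence are closed under inverse homomorphisms.

\begin{theorem}[\cite{BMM21}; the first item goes back to~\cite{FV98,Kun13,Bul17,Zhu20}]\label{thm:bmm}
\leavevmode
\begin{enumerate}
\item Every problem in MMSNP is in P or NP-complete.
\item Let $\bB$ be $\omega$-categorical with $\Csp(\bB)$ in MMSNP. If $\Pol(\bB)$ has a uniformly continuous minor-preserving map to the clone of projections, then $\Csp(\bB)$ is NP-complete. Otherwise it is in P.
\item It is decidable whether one MMSNP sentence implies another, whether an MMSNP sentence is equivalent to a first-order sentence, and, if P differs from NP, whether it describes a problem in P.
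\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:disjunction}
From finitely many MMSNP sentences one can compute an MMSNP sentence that is equivalent to their disjunction.
\end{lemma}
\begin{proof}
Let the sentences be $\Phi_1,\dots,\Phi_m$, with disjoint sets of quantified symbols. Quantify all these symbols and further symbols $S_1,\dots,S_m$. Use the conjunct $\neg(\neg S_1(x)\wedge\dots\wedge\neg S_m(x))$, the conjuncts $\neg(S_i(x)\wedge\neg S_i(y))$ for $i\in[m]$, and the conjunct $\neg(\alpha\wedge\beta\wedge S_i(z))$ for each conjunct $\neg(\alpha\wedge\beta)$ of $\Phi_i$, where $z$ is a new variable. For $m=0$, take an unsatisfiable sentence.
\end{proof}

\subsection{Coloured structures}
Let $\Gamma$ be a finite set. A \emph{$\Gamma$-coloured structure} is a pair $(\bA,\chi)$ of a $\tau$-structure and a map $\chi\colon A\to\Gamma$. We regard it as a structure with one additional unary relation for each colour, so homomorphisms preserve colours. For coloured structures $\bA$ and $\bB$ we write $\bB\to_k\bA$ if every substructure of $\bB$ with at most $k$ elements maps to $\bA$.

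A \emph{$k$-pattern} is a $\Gamma$-coloured structure with domain $[j]$ for some $j\leq k$. For a set $\cF$ of $k$-patterns, let $\Phi_\cF$ say that the input has a $\Gamma$-colouring to which no member of $\cF$ maps. This is an MMSNP sentence: its conjuncts state that each element has exactly one colour, and negate the conjunction of the atoms of each member of $\cF$. If $\cF$ consists of all $k$-patterns that do not map to $(\bA,\chi)$, then
\begin{equation}\label{eq:patterns}
\bB\models\Phi_\cF\quad\Longleftrightarrow\quad(\bB,\psi)\to_k(\bA,\chi)\text{ for some }\psi\colon B\to\Gamma,
\end{equation}
because the homomorphic image of a $k$-pattern has at most $k$ elements.

We use Theorem~\ref{thm:rossman} in the following form.

\begin{lemma}\label{lem:saturation}
From $\tau$, $\Gamma$, and $q$ one can compute $k\geq1$ with the following property. If $\bA$ and $\bB$ are $\Gamma$-coloured structures with $\bB\to_k\bA$, then there are $\Gamma$-coloured structures $\widehat\bA$ and $\widehat\bB$ such that
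\[\widehat\bA\to\bA,\qquad\bB\to\widehat\bB,\qquad\widehat\bA\equiv_q\widehat\bB.\]
\end{lemma}
\begin{proof}
Let $\rho$ be given by Theorem~\ref{thm:rossman} for the signature $\tau\cup\Gamma$. Up to equivalence there are finitely many existential positive sentences of rank at most $\rho$, and one can compute $k$ such that each is equivalent to a disjunction of primitive positive sentences with at most $k$ quantifiers. If such a primitive positive sentence holds in $\bA\sqcup\bB$, then its witnesses include at most $k$ elements of $\bB$. Since $\bB\to_k\bA$, it also holds in $\bA$. Hence $\bA$ and $\bA\sqcup\bB$ satisfy the same existential positive sentences of rank at most $\rho$.

Let $\widetilde\bA$ and $\widetilde\bB$ be the structures that Theorem~\ref{thm:rossman} provides for $\bA$ and $\bA\sqcup\bB$. Both map to coloured structures, so none of their elements has two colours. Some elements may have no colour. Let $\widehat\bA$ and $\widehat\bB$ be the substructures on the coloured elements. Then $\widehat\bA\to\bA$, and a homomorphism from $\bB$ to $\widetilde\bB$ has its image in $\widehat\bB$. Relativising quantifiers to the coloured elements does not increase the rank, so $\widehat\bA\equiv_q\widehat\bB$.
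\end{proof}

\subsection{Witnesses of small degree}\label{sect:witnesses}
Let $\sigma$ be a signature disjoint from $\tau$.

\begin{definition}
Let $\theta$ be a first-order $(\tau\cup\sigma)$-sentence, and let $\cU$ be any isomorphism-closed class of $\sigma$-structures. Then $\cK(\theta,\cU)$ is the class of all $\tau$-structures $\bA$ for which some $\bU\in\cU$ with the same domain, called a \emph{witness}, satisfies $\bA\cup\bU\models\theta$. The class $\cU$ has \emph{small degree} if there is a function $\Delta(N)=N^{o(1)}$ such that every member of $\cU$ with $N$ elements has degree at most $\Delta(N)$.
\end{definition}

We do not require that membership in $\cU$ is decidable.

\begin{example}
If all symbols in $\sigma$ are unary, then every $\sigma$-structure has degree zero. Taking for $\cU$ the class of all $\sigma$-structures gives monadic NP. One may also impose arbitrary conditions on the cardinalities of the sets.
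\end{example}

\begin{example}
Let $\cU$ consist of all expansions of successor relations by $c$ unary relations. This covers monadic NP with a built-in successor, and other built-in relations of small degree, as studied in~\cite{FSV95,Sch96}, are covered in the same way. Letting $\cU$ consist of tuples of permutations gives one of the fragments of binary NP considered in~\cite{DLS98}.
\end{example}

\section{Local Types}\label{sect:local}
Fix $\tau$, $\sigma$, and $q\geq1$, and put $r:=2^q$. Let $\bN$ be a $(\tau\cup\sigma)$-structure with domain $V$, and let $G$ be a graph on $V$ that contains the Gaifman graph of $\bN$. The \emph{ball} around $v\in V$ is the substructure of $\bN$ on the vertices at distance at most $r$ from $v$ in $G$, expanded by unary relations $L_0,\dots,L_r$. Here $L_j$ consists of the vertices at distance exactly $j$.

Fix a finite set $\Gamma$ whose size is a computable upper bound on the number of classes of $\equiv_q$ in the signature $\tau\cup\sigma\cup\{L_0,\dots,L_r\}$, and name these classes by distinct elements of $\Gamma$. The \emph{local type} $\lambda(v)\in\Gamma$ is the class of the ball around $v$. The set $\Gamma$ depends only on $\tau$, $\sigma$, and $q$. It will be the set of colours of our MMSNP sentences.

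\subsection{Substitution}
If a structure is attached to $\bN$ at vertices that are far apart, then only its first-order properties and the local types of these vertices matter.

\begin{lemma}\label{lem:substitution}
Let $Z\subseteq V$ be a set of vertices at pairwise distance greater than $2r+1$ in $G$. Let $\bD$ and $\bD'$ be $\tau$-structures with domain $Z$ such that $(\bD,\lambda|_Z)\equiv_q(\bD',\lambda|_Z)$. Then $\bN\cup\bD\equiv_q\bN\cup\bD'$.
\end{lemma}
\begin{proof}
The \emph{depth} of a vertex is its distance from $Z$ in $G$, possibly infinite. A vertex $u$ of depth at most $r$ lies in the ball around exactly one element of $Z$, its \emph{centre}, and its depth is its distance from that centre. The depths of adjacent vertices differ by at most one. If both depths are at most $r$, then the centres agree.

Duplicator runs one auxiliary game on $(\bD,\lambda|_Z)$ and $(\bD',\lambda|_Z)$. For each pair $(z,z')$ that is played in this game we have $\lambda(z)=\lambda(z')$, and she runs a further game on the balls around $z$ and $z'$. In all these games she follows winning strategies for $q$ rounds. After $i$ rounds of the main game she has an integer $\ell\geq0$ with $\ell+2^{q-i}\leq r$ such that each pair $(u,u')$ played so far is of one of two kinds.
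\begin{itemize}
\item It is \emph{inner}: $u$ and $u'$ have the same depth, which is at most $\ell$, their centres have been paired in the game on $Z$, and $(u,u')$ has been played in the game on the corresponding balls.
\item It is \emph{outer}: $u=u'$, and the depth is greater than $\ell+2^{q-i}$.
\end{itemize}
Initially $\ell=0$. Suppose that $i<q$ and that Spoiler chooses $u$ in either structure. Put $w:=2^{q-i-1}$. If the depth of $u$ is greater than $\ell+w$, then Duplicator answers with $u$ and keeps $\ell$. Otherwise she plays the centre of $u$ in the game on $Z$, plays $u$ in the game on the two resulting balls, and copies the answer. It has the same depth as $u$, since the relations $L_j$ are preserved. She then replaces $\ell$ by $\ell+w$. In both cases the invariant is maintained.

After $q$ rounds, inner vertices have depth at most $\ell$ and outer vertices have depth at least $\ell+2$. An inner and an outer vertex are therefore neither equal nor adjacent. Centres are paired injectively, so the pairs played form a partial bijection. Consider a tuple of played vertices that lies in a relation of $\bN\cup\bD$.

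If the tuple lies in that relation of $\bN$, then its entries are pairwise equal or adjacent in $G$. So they are all outer, or all inner with a common centre. In the first case the tuple is its own image. In the second case its image lies in the relation by the game on the balls.

If the tuple lies in that relation of $\bD$, then its entries have depth zero. They are their own centres, and so are their images. The image tuple lies in the relation of $\bD'$ by the game on $Z$.

The same argument applies in the opposite direction, so Duplicator wins.
\end{proof}

\subsection{Blocks}\label{sect:blocks}
Let $D$ and $V$ be finite sets. We consider a finite family $(f_i)_{i\in I}$ of maps from $D$ to $V$, called \emph{blocks}, together with a graph $H$ on $V$. For $J\subseteq I$, let $G_J$ be obtained from $H$ by turning $f_j(D)$ into a clique for each $j\in J$. We write $\dist_J$ for the distance in $G_J$, and $I-i$ for $I\setminus\{i\}$.

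\begin{definition}
The block $f_i$ is \emph{$g$-separated} (with respect to $H$) if
\[\dist_{I-i}\big(f_i(d),f_i(d')\big)>g\qquad\text{for all distinct }d,d'\in D.\]
\end{definition}

Note that a $g$-separated block is injective. Now let $\bD$ be a $\tau$-structure with domain $D$, and let $\bU$ be a $\sigma$-structure with domain $V$ and Gaifman graph $H$. For $J\subseteq I$, let $\bN_J$ be the expansion of $\bU$ in which $R\in\tau$ denotes $\bigcup_{j\in J}f_j(R^\bD)$. The graph $G_J$ contains the Gaifman graph of $\bN_J$. We write $\lambda_J(v)$ for the local type of $v$ with respect to $\bN_J$ and $G_J$.

\begin{lemma}\label{lem:critical}
For every $v\in V$ there are at most $q|\Gamma|$ indices $i$ such that $f_i$ is $(2r+1)$-separated, $v\in f_i(D)$, and $\lambda_{I-i}(v)\neq\lambda_I(v)$.
\end{lemma}
\begin{proof}
Let $S$ be the set of indices of the $(2r+1)$-separated blocks whose image contains $v$, and let $J:=I\setminus S$. For $i\in S$ put $Z_i:=f_i(D)\setminus\{v\}$, and define
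\[V_*:=\{u\mid\dist_J(u,v)\leq r\},\qquad V_i:=\{u\mid\dist_J(u,Z_i)\leq r-1\}.\]
These sets are pairwise disjoint, and no edge of $G_J$ joins two of them. Indeed, if $V_i$ meets or is adjacent to $V_*$, then $\dist_J(z,v)\leq2r$ for some $z\in Z_i$. If $V_i$ meets or is adjacent to $V_j$ with $j\neq i$, then $\dist_J(z,z')\leq2r-1$ for some $z\in Z_i$ and $z'\in Z_j$, and $z'$ is adjacent to $v$ in $G_{I-i}$. In both cases $\dist_{I-i}(z,v)\leq2r$, contrary to $i\in S$.

Let $T\subseteq S$. Every vertex of a block from $T$ is equal or adjacent to $v$ in $G_{J\cup T}$, so a shortest path from $v$ can use such a block only in its first step. The ball around $v$ in $\bN_{J\cup T}$ therefore has the domain $V_*\cup\bigcup_{i\in T}V_i$. The distance from $v$ is $\dist_J(u,v)$ for $u\in V_*$ and $1+\dist_J(u,Z_i)$ for $u\in V_i$, and so does not depend on $T$. A tuple of this ball that comes from $\bN_J$ lies within a single one of our sets. A tuple that comes from the block $i\in T$ lies within $V_i\cup\{v\}$. Hence the ball equals
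\[\bC_*\cup\bigcup_{i\in T}\bC_i,\]
where $\bC_*$ is the ball around $v$ in $\bN_J$, and $\bC_i$ is the substructure on $V_i\cup\{v\}$ of the ball around $v$ in $\bN_{J\cup\{i\}}$. Any two of these structures have only $v$ in common, and $L_0$ denotes $\{v\}$ in each of them.

Compare $T=S$ with $T=S\setminus\{i\}$. By Lemma~\ref{lem:gluing}, we have $\lambda_{I-i}(v)=\lambda_I(v)$ whenever $\bC_i$ is equivalent to $\bC_j$ for at least $q$ other indices $j\in S$. This leaves at most $q$ exceptions in each class of $\equiv_q$.
\end{proof}

\subsection{Random blocks}
We need a family of blocks that is chosen \emph{before} the witness, and in which many blocks are separated whatever the witness is.

\begin{lemma}\label{lem:random}
Let $\pi\colon D\to A$ be a map between non-empty finite sets, let $g,m,t\geq1$ be integers, and let $\Delta(N)=N^{o(1)}$. For sufficiently large $n$, put $V_a:=\{a\}\times[n]$ and $V:=\bigcup_{a\in A}V_a$. Then there is a family $(f_i)_{i\in I}$ of blocks, with $f_i(d)\in V_{\pi(d)}$ for all $i$ and $d$, that has the following property.

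For every graph $H$ on $V$ of maximum degree at most $\Delta(|V|)$, and all sets $W_a\subseteq V_a$ with $|W_a|\geq n/m$, more than $t|V|$ of the blocks are $g$-separated with respect to $H$ and have their image in $\bigcup_aW_a$.
\end{lemma}
\begin{proof}
Put $s:=|D|$, $p:=m^{-s}$, $M:=\lceil n^{1+1/(4g)}\rceil$, and $I:=[M]$. Choose all values $f_i(d)\in V_{\pi(d)}$ independently and uniformly at random. We show that each of the following three statements holds with probability tending to $1$ as $n$ grows. Throughout, $H$ and the $W_a$ range over the objects allowed in the lemma.

\emph{(a) For all choices of the $W_a$, at least $pM/2$ blocks have their image in $\bigcup_aW_a$.} For a fixed choice, each block has this property with probability at least $p$, independently of the others. By the Chernoff bound and a union bound, (a) fails with probability at most $2^{|A|n}e^{-pM/8}$, which tends to $0$.

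\emph{(b) For all $H$ and all $J\subseteq I$, each vertex has at most $\sqrt n$ vertices within distance $g$ in $G_J$.} The number of pairs $(i,d)$ with $f_i(d)=v$ is a sum of independent indicator variables with mean at most $sM/n$. With probability at least $1-|V|e^{-sM/(3n)}$, it is at most $2sM/n$ for all $v$. In that case each $G_J$ has maximum degree at most $\Delta(|V|)+2s^2M/n=n^{1/(4g)+o(1)}$. The number of vertices within distance $g$ of a given vertex is then at most $n^{1/4+o(1)}$.

\emph{(c) For all $H$, fewer than $pM/4$ blocks fail to be $g$-separated.} Call an index $i\notin J$ \emph{$J$-bad} if $\dist_J(f_i(d),f_i(d'))\leq g$ for some $d\neq d'$. Suppose that (c) fails for $H$. If $f_i$ is not $g$-separated, then a path that shows this uses at most $g$ other blocks. So $i$ is $J$-bad with probability at least $2^{-g-1}$ when $J$ is a uniformly random subset of $I$. Hence there are $J\subseteq I$ and $K\subseteq I\setminus J$ such that all indices in $K$ are $J$-bad and $|K|\geq\delta M$, where $\delta:=p\,2^{-g-3}$.

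Now fix $H$, $J$, and $K$, and condition on the blocks $f_j$ with $j\in J$. If $G_J$ satisfies the bound in (b), then each $i\in K$ is $J$-bad with probability at most $s^2/\sqrt n$, and these events are independent. The number of graphs $H$ is at most $(|V|+1)^{|V|\Delta(|V|)}$, which is at most $2^M$ for large $n$. The number of pairs $(J,K)$ is at most $4^M$. So the probability that (b) holds and (c) fails is at most $8^M(s^2/\sqrt n)^{\delta M}$, which tends to $0$.

Choose a family that satisfies (a) and (c). For all $H$ and $W_a$, at least $pM/4$ blocks have both required properties. For large $n$ this exceeds $t|A|n=t|V|$.
\end{proof}

\section{The Preservation Theorem}\label{sect:preservation}
Let $\theta$ be a first-order $(\tau\cup\sigma)$-sentence of quantifier rank at most $q$, where $q\geq1$. Let $\cU$ have small degree, with bound $\Delta$, and put $\cK:=\cK(\theta,\cU)$. Let $r$ and $\Gamma$ be as in Section~\ref{sect:local}, and let $k$ be given by Lemma~\ref{lem:saturation} for $\tau$, $\Gamma$, and $q$. We prove an interpolation statement that does not assume any closure property of $\cK$.

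\begin{theorem}\label{thm:interpolation}
There is an MMSNP sentence $\Phi$ with the following properties.
\begin{enumerate}
\item If every structure that maps to $\bA$ belongs to $\cK$, then $\bA\models\Phi$.
\item Every finite model of $\Phi$ maps to a member of $\cK$.
\end{enumerate}
Moreover, $\Phi$ is equivalent to a disjunction of sentences $\Phi_\cF$, where each $\cF$ is a set of $\Gamma$-coloured $k$-patterns.
\end{theorem}

\subsection{Finding a colouring}
The following proposition is the core of the argument.

\begin{proposition}\label{prop:colouring}
Suppose that every structure that maps to $\bA$ belongs to $\cK$. Then there is a map $\chi\colon A\to\Gamma$ such that, whenever $(\bB,\psi)\to_k(\bA,\chi)$, the $\tau$-structure $\bB$ maps to a member of $\cK$.
\end{proposition}
\begin{proof}
Suppose not. Then for every $\chi\colon A\to\Gamma$ there is a coloured structure $\bB_\chi\to_k(\bA,\chi)$ whose $\tau$-reduct maps to no member of $\cK$. Lemma~\ref{lem:saturation} gives coloured structures $\widehat\bA_\chi\equiv_q\widehat\bB_\chi$ such that $\bB_\chi\to\widehat\bB_\chi$, and a homomorphism $\pi_\chi$ from $\widehat\bA_\chi$ to $(\bA,\chi)$. The colouring of $\widehat\bA_\chi$ is thus $\chi\circ\pi_\chi$.

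\medskip
\emph{The structure $\bD$.} Let $b$ be the largest size of a structure $\widehat\bB_\chi$, and let $P:=A\times[b+q]$. Let $\bD$ be the disjoint union of the $\tau$-reducts of all the $\widehat\bA_\chi$ and of the set $P$, which carries no tuples. The maps $\pi_\chi$ and the first projection of $P$ combine to a homomorphism $\pi\colon\bD\to\bA$.

\medskip
\emph{A yes-instance and its witness.} Apply Lemma~\ref{lem:random} to $\pi$ with
\[g:=2r+1,\qquad m:=|\Gamma|,\qquad t:=q|\Gamma|,\]
and obtain $V=A\times[n]$ and blocks $(f_i)_{i\in I}$. Consider the $\tau$-structure on $V$ in which $R$ denotes $\bigcup_{i\in I}f_i(R^\bD)$. The first projection is a homomorphism from this structure to $\bA$, so the structure belongs to $\cK$. Let $\bU\in\cU$ be a witness and let $H$ be its Gaifman graph, which has maximum degree at most $\Delta(|V|)$. In the notation of Section~\ref{sect:blocks}, we have $\bN_I\models\theta$.

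\medskip
\emph{A typical block.} For $a\in A$, let $\chi(a)$ be a most frequent value of $\lambda_I$ on $V_a$, and let $W_a$ be the set of vertices of $V_a$ with this value. Then $|W_a|\geq n/m$. By Lemma~\ref{lem:random}, more than $t|V|$ blocks are $g$-separated and have their image in $\bigcup_aW_a$. By Lemma~\ref{lem:critical}, for at most $t|V|$ of them does the removal of the block change the local type of one of its vertices. So there is a $g$-separated block $f_i$ such that
\begin{equation}\label{eq:typical}
\lambda_{I-i}(f_i(d))=\lambda_I(f_i(d))=\chi(\pi(d))\qquad\text{for all }d\in D.
\end{equation}
Since $f_i$ is injective, we may identify $D$ with $f_i(D)$. Then $\bN_I=\bN_{I-i}\cup\bD$, and the elements of $D$ have pairwise distance greater than $2r+1$ in $G_{I-i}$.

\medskip
\emph{The exchange.} For the map $\chi$ just defined we have
\[(\bD,\chi\circ\pi)=\widehat\bA_\chi\sqcup\bE\sqcup\bP,\]
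where $\bP$ is the coloured set $P$ and $\bE$ comprises the remaining summands. Every colour in $\chi(A)$ occurs at least $b+q$ times in $\bP$, and no other colour occurs there. Every colour that occurs in $\widehat\bB_\chi$ also occurs in $\widehat\bA_\chi$, as $q\geq1$, and so lies in $\chi(A)$. Hence there is an injective colour-preserving map $\iota$ from the domain of $\widehat\bB_\chi$ to $P$.

Let $\bD'$ be obtained from $\bD$ by deleting all $\tau$-tuples of the summand $\widehat\bA_\chi$ and adding the images under $\iota$ of all $\tau$-tuples of $\widehat\bB_\chi$. The domain is unchanged, and
\[(\bD',\chi\circ\pi)\cong\widehat\bB_\chi\sqcup\bE\sqcup\bP'.\]
Here $\bP'$ consists of the elements of $\widehat\bA_\chi$ and the elements of $P$ outside the image of $\iota$, and has no $\tau$-tuples. Both $\bP$ and $\bP'$ have at least $q$ elements of each colour in $\chi(A)$ and none of any other colour, so $\bP\equiv_q\bP'$. It follows that $(\bD,\chi\circ\pi)\equiv_q(\bD',\chi\circ\pi)$.

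By~\eqref{eq:typical}, Lemma~\ref{lem:substitution} applies to $\bN_{I-i}$, the graph $G_{I-i}$, and $Z=D$. It gives
\[\bN_{I-i}\cup\bD'\;\equiv_q\;\bN_{I-i}\cup\bD\;=\;\bN_I.\]
Thus $\bN_{I-i}\cup\bD'$ satisfies $\theta$. Its $\sigma$-reduct is still $\bU$, so its $\tau$-reduct belongs to $\cK$. But the $\tau$-reduct of $\bB_\chi$ maps to this structure, via $\widehat\bB_\chi$ and $\iota$. This contradicts the choice of $\bB_\chi$.
\end{proof}

\subsection{Proof of the preservation theorem}
\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
Call a set $\cF$ of $k$-patterns \emph{sound} if every finite model of $\Phi_\cF$ maps to a member of $\cK$. There are finitely many sets of $k$-patterns. By Lemma~\ref{lem:disjunction}, the disjunction of the sentences $\Phi_\cF$ with $\cF$ sound is equivalent to an MMSNP sentence $\Phi$. Item (2) holds by definition.

For item (1), let $\chi$ be given by Proposition~\ref{prop:colouring}, and let $\cF$ be the set of $k$-patterns that do not map to $(\bA,\chi)$. By~\eqref{eq:patterns}, the set $\cF$ is sound and $\bA\models\Phi_\cF$. Hence $\bA\models\Phi$.
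\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the first part of Theorem~\ref{thm:small}]
Suppose that $\cK$ is closed under inverse homomorphisms, and let $\Phi$ be given by Theorem~\ref{thm:interpolation}. By item (1), every member of $\cK$ satisfies $\Phi$. By item (2), every finite model of $\Phi$ belongs to $\cK$. This proves the first part of Theorem~\ref{thm:small}. Monadic NP is the special case of witnesses of degree zero. Conversely, MMSNP is contained in monadic NP, and its sentences define classes that are closed under inverse homomorphisms.
\end{proof}

\section{A Dichotomy for Monadic NP}\label{sect:consequences}
Theorem~\ref{thm:dichotomy} follows from Theorem~\ref{thm:main} and the first two items of Theorem~\ref{thm:bmm}, because every CSP is closed under inverse homomorphisms. By Theorem~\ref{thm:small}, the same dichotomy holds for witnesses of small degree.

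\subsection{Deciding the border}
The proof of Theorem~\ref{thm:interpolation} does not tell us which sets of patterns are sound. We get around this with the decidability of containment for MMSNP.

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
Given a monadic NP sentence $\Theta$, compute $\Gamma$ and $k$. Using Lemma~\ref{lem:disjunction}, list an MMSNP sentence for every disjunction of sentences $\Phi_\cF$, where $\cF$ ranges over the sets of $k$-patterns. The list is finite. Under the promise, one of its members is equivalent to $\Theta$ on finite structures.

Enumerate all finite $\tau$-structures. For each one, delete from the list the sentences whose truth value on this structure differs from that of $\Theta$. Then test whether the remaining sentences are pairwise equivalent, which is decidable by Theorem~\ref{thm:bmm}. If they are, output one of them.

A correct sentence is never deleted, so any output is correct. Every incorrect sentence is eventually deleted, so the algorithm terminates.
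\end{proof}

Consequently, the three questions in the last item of Theorem~\ref{thm:bmm} are decidable for monadic NP sentences under the same promise. So is Datalog-rewritability of the complement, which Mottet, Nagy, Pinsker, and Wrona~\cite{MNPW21} proved decidable for MMSNP.

\subsection{A lower bound}
To show that a CSP is not in monadic NP, it now suffices to rule out MMSNP, and this requires no games. Let $\cT$ be the class of loopless digraphs whose underlying graph has a $2$-colouring of the edges without a monochromatic triangle. This class is defined by a single existential quantifier over sets of edges.

\begin{proposition}\label{prop:triangle}
The class $\cT$ is not of the form $\cK(\theta,\cU)$ with $\cU$ of small degree. In particular, it is not in monadic NP.
\end{proposition}
\begin{proof}
Edge colourings can be pulled back along homomorphisms, so $\cT$ is closed under inverse homomorphisms. By Theorem~\ref{thm:small}, it suffices to show that no MMSNP sentence $\Phi$ defines $\cT$. Suppose that $\Phi$ does, and that it has $c$ set quantifiers and $k$ first-order variables.

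There are infinitely many minimal Ramsey graphs for the triangle~\cite{BEL76,NR78}. So there is a graph $\bB\notin\cT$ all of whose substructures with at most $k$ elements are in $\cT$. Their disjoint union $\bD$ is in $\cT$ as well. Apply Lemma~\ref{lem:random} with $|A|=1$, $g=2$, $m=2^c$, and $t=1$, and take $H$ without edges. Let $\bN$ be the graph on $V$ formed by the copies of $\bD$ under the $2$-separated blocks. Each edge of $\bN$ belongs to exactly one copy, and each triangle lies within one copy. Hence $\bN\in\cT$.

Fix sets $X_1,\dots,X_c$ that witness $\bN\models\Phi$. At least $n/2^c$ vertices belong to exactly the same sets, and one copy of $\bD$ consists of such vertices. Put every element of $\bB$ into exactly these sets. A conjunct of $\Phi$ that fails in this expansion fails on at most $k$ elements. It then also fails in the copy of $\bD$, which is impossible. Thus $\bB\models\Phi$, a contradiction.
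\end{proof}

\subsection{Limits of the theorem}
The class of acyclic digraphs equals $\Csp(\mathbb Q;<)$, and it is well known not to be in MMSNP. Indeed, consider an MMSNP sentence with $k$ first-order variables that holds on all directed paths. In a witnessing colouring of a long path, some sequence of $k$ colours occurs at two positions that are more than $k$ apart. Closing the segment between these positions to a cycle creates no new coloured subpath with at most $k$ vertices. So the cycle satisfies the sentence, too.

\begin{example}
A digraph is acyclic if and only if for every vertex $x$ there is a set that contains the out-neighbours of $x$, is closed under taking out-neighbours, and does not contain $x$. Theorem~\ref{thm:main} therefore fails if one universal first-order quantifier is allowed in front of the set quantifiers.
\end{example}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:small}]
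For every $h\geq1$, we define acyclicity with witnesses of degree $O(N^{1/h})$. Number the vertices of an acyclic digraph $0,\dots,N-1$ along a topological order. Write these numbers with $h$ digits in base $\max(2,\lceil N^{1/h}\rceil)$, most significant digit first. Let $E_j(x,y)$ hold if $x<y$ and the two numbers differ only in digit $j$. The structure $(E_1,\dots,E_h)$ has degree $O(N^{1/h})$.

Let $x\prec y$ be the first-order formula saying that for some $j\in[h]$ there are $x',y'$ with $E_j(x',y')$ such that $x'$ is reached from $x$, and $y'$ from $y$, by at most $h$ backward steps along relations $E_{j'}$ with $j'>j$. In the witness above, $x\prec y$ implies $x<y$. Conversely, if $x<y$, let $j$ be the first digit in which they differ, and obtain $x'$ and $y'$ by setting all later digits to zero. So $\prec$ defines the topological order.

Let $\theta$ say that $\prec$ is irreflexive and transitive and contains the edge relation of the input. Every acyclic digraph has a witness for $\theta$ of degree $O(N^{1/h})$, and a digraph with any witness for $\theta$ is acyclic.
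\end{proof}

\section{Conclusion and Open Problems}
Within monadic NP, the syntactic restrictions that define MMSNP amount exactly to closure under inverse homomorphisms. The complexity dichotomy, its algebraic description, and its decidability therefore hold for all CSPs in monadic NP. The argument takes Rossman's saturation theorem as a black box and does not give a new proof of it. We end with three questions.

\begin{enumerate}
\item Is every CSP that can be defined by guessing sets of input tuples, followed by an arbitrary first-order sentence, definable in the guarded logic GMSNP of~\cite{BCLW14}? Our blocks are attached to each other at single vertices. For this question they would have to share whole tuples.
\item Does Theorem~\ref{thm:main} hold in the presence of a built-in linear order? Acyclicity shows that it fails if the order may be guessed.
\item The set of colours $\Gamma$ is very large. If a CSP is defined in monadic NP with $c$ set quantifiers, is it defined in MMSNP with a number of set quantifiers that depends only on $c$? For $c=0$ this is Rossman's theorem.
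\end{enumerate}

\begin{thebibliography}{MNPW21}

\bibitem[AF90]{AF90}
M.~Ajtai and R.~Fagin.
Reachability is harder for directed than for undirected finite graphs.
\emph{Journal of Symbolic Logic}, 55(1):113--150, 1990.

\bibitem[BFHP26]{BFHP26}
A.~Barsukov, R.~Feller, M.~Hadek, and D.~Perinti.
Cut-homotopies and the complexity of edge-coloring problems.
arXiv:2607.09631, 2026.

\bibitem[BCLW14]{BCLW14}
M.~Bienvenu, B.~ten Cate, C.~Lutz, and F.~Wolter.
Ontology-based data access: a study through disjunctive Datalog, CSP, and MMSNP.
\emph{ACM Transactions on Database Systems}, 39(4), 2014.

\bibitem[BKR21]{BKR21}
M.~Bodirsky, S.~Kn\"auer, and S.~Rudolph.
Datalog-expressibility for monadic and guarded second-order logic.
In \emph{Proceedings of ICALP}, 2021.

\bibitem[BMM21]{BMM21}
M.~Bodirsky, F.~Madelaine, and A.~Mottet.
A proof of the algebraic tractability conjecture for monotone monadic SNP.
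\emph{SIAM Journal on Computing}, 50(4):1359--1409, 2021.
First circulated in 2018 as \emph{A universal-algebraic proof of the complexity dichotomy for Monotone Monadic SNP}.

\bibitem[BPP21]{BPP21}
M.~Bodirsky, M.~Pinsker, and A.~Pongr\'acz.
Projective clone homomorphisms.
\emph{Journal of Symbolic Logic}, 86(1):148--161, 2021.

\bibitem[Bul17]{Bul17}
A.~A. Bulatov.
A dichotomy theorem for nonuniform CSPs.
In \emph{Proceedings of FOCS}, 2017.

\bibitem[BEL76]{BEL76}
S.~A. Burr, P.~Erd\H{o}s, and L.~Lov\'asz.
On graphs of Ramsey type.
\emph{Ars Combinatoria}, 1:167--190, 1976.

\bibitem[DLS98]{DLS98}
A.~Durand, C.~Lautemann, and T.~Schwentick.
Subclasses of binary NP.
\emph{Journal of Logic and Computation}, 8(2):189--207, 1998.

\bibitem[EH66]{EH66}
P.~Erd\H{o}s and A.~Hajnal.
On chromatic number of graphs and set-systems.
\emph{Acta Mathematica Academiae Scientiarum Hungaricae}, 17:61--99, 1966.

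\bibitem[FSV95]{FSV95}
R.~Fagin, L.~J. Stockmeyer, and M.~Y. Vardi.
On monadic NP vs.\ monadic co-NP.
\emph{Information and Computation}, 120(1):78--92, 1995.

\bibitem[FV98]{FV98}
T.~Feder and M.~Y. Vardi.
The computational structure of monotone monadic SNP and constraint satisfaction: a study through Datalog and group theory.
\emph{SIAM Journal on Computing}, 28(1):57--104, 1998.

\bibitem[FV03]{FV03}
T.~Feder and M.~Y. Vardi.
Homomorphism closed vs.\ existential positive.
In \emph{Proceedings of LICS}, 2003.

\bibitem[GR26]{GR26}
S.~Guzm\'an-Pro and J.~Rydval.
The polynomial hierarchy and $\omega$-categorical CSPs.
arXiv:2604.24539, 2026.

\bibitem[Kun13]{Kun13}
G.~Kun.
Constraints, MMSNP and expander relational structures.
\emph{Combinatorica}, 33(3):335--347, 2013.

\bibitem[Lib04]{Lib04}
L.~Libkin.
\emph{Elements of Finite Model Theory}.
Springer, 2004.

\bibitem[MNPW21]{MNPW21}
A.~Mottet, T.~Nagy, M.~Pinsker, and M.~Wrona.
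Smooth approximations and relational width collapses.
In \emph{Proceedings of ICALP}, 2021.

\bibitem[NR78]{NR78}
J.~Ne\v{s}et\v{r}il and V.~R\"odl.
The structure of critical Ramsey graphs.
\emph{Acta Mathematica Academiae Scientiarum Hungaricae}, 32:295--300, 1978.

\bibitem[Ros08]{Ros08}
B.~Rossman.
Homomorphism preservation theorems.
\emph{Journal of the ACM}, 55(3), Article 15, 2008.

\bibitem[Sch96]{Sch96}
T.~Schwentick.
On winning Ehrenfeucht games and monadic NP.
\emph{Annals of Pure and Applied Logic}, 79(1):61--92, 1996.

\bibitem[Zhu20]{Zhu20}
D.~Zhuk.
A proof of the CSP dichotomy conjecture.
\emph{Journal of the ACM}, 67(5), Article 30, 2020.

\end{thebibliography}

\end{document}
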